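\documentclass[smallextended]{svjour3}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\mathchardef\mhyphen="2D
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Po}{\operatorname{P}}
\newcommand{\IP}{\operatorname{IP}}
\newcommand{\SP}{\operatorname{SP}}
\newcommand{\WMIP}{{\rm W\!\mhyphen MIP}}
\newcommand{\Gap}{\operatorname{GapSVP}}
\newcommand{\one}{\mathbf{1}}
\spnewtheorem{const}{Construction}{\bfseries}{\itshape}

\title{Integer Programs with Integrality Number One Are as Hard as Lattice Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The integrality number of an integer program counts the integer constraints that a mixed integer relaxation needs in order to describe the integer hull.
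If these constraints are few and known, then Lenstra's algorithm solves the program in polynomial time.
We show that their existence alone does not help, even if one constraint suffices: a polynomial time algorithm for set partitioning problems of integrality number at most one would approximate the length of a shortest vector in every $d$-dimensional lattice within a factor of $d^3$ in randomized polynomial time.
In our instances a single Chv\'atal--Gomory cut with $0/1$ coefficients produces the integer hull.
Under the standard assumption that this lattice problem is hard, we obtain a negative answer to the question of whether integer programs of Chv\'atal rank one are tractable, and we prove that the cutting planes proof system is not weakly automatable.
These results cannot be strengthened to NP-hardness unless $\mathrm{NP}=\mathrm{coNP}$.
\end{abstract}

\section{Introduction.}\label{secIntro}

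For $A\in\Z^{m\times n}$ of rank $n$ and $b\in\Z^m$, write
\[
\Po(A,b):=\{x\in\R^n: Ax\le b\}
\quad\text{and}\quad
\IP(A,b):=\conv(\Po(A,b)\cap\Z^n).
\]
A matrix $W\in\Z^{k\times n}$ gives the relaxation
\[
\WMIP(A,b):=\conv\{x\in\Po(A,b): Wx\in\Z^k\}.
\]
Paat, Schl\"oter and Weismantel~\cite{PSW} define the \emph{integrality number} $i(A,b)$ as the least $k$ for which some $W\in\Z^{k\times n}$ satisfies $\WMIP(A,b)=\IP(A,b)$.
The interest of this number is algorithmic.
Given such a $W$ with a fixed number of rows, the algorithm of Lenstra~\cite{Lenstra} decides in polynomial time whether $\Po(A,b)$ contains an integer point.

The definition, however, only asks that $W$ exist.
Is integer programming tractable whenever $i(A,b)$ is bounded, with no $W$ supplied?
For $i(A,b)=0$ it is, because solving the linear relaxation requires no proof that the relaxation is integral.
We show that the answer changes at $i(A,b)=1$.

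Our evidence comes from the geometry of numbers.
For an invertible $B\in\Q^{d\times d}$, let $\lambda_1(B)$ be the Euclidean length of a shortest non-zero vector of the lattice $B\Z^d$.
The problem $\Gap_\gamma$ asks to distinguish
\[
\lambda_1(B)\le 1 \qquad\text{from}\qquad \lambda_1(B)>\gamma(d).
\]
No polynomial time algorithm is known for any polynomial $\gamma$, and the worst-case hardness of this problem is a basic assumption of lattice-based cryptography~\cite{MR,Regev09}.

\subsection{Related work.}

Paat et al.~\cite{PSW} bound $i(A,b)$ in terms of the largest minor of $A$ and the rank of the rows outside a basis, and they construct a suitable $W$ in polynomial time.
Bader et al.~\cite{BHWZ} obtain matrices $W$ from affine TU decompositions and show that finding such decompositions is NP-hard.
Hardness of finding $W$ does not settle our question, because an algorithm may solve the integer program without ever finding $W$.

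The same question has been studied for cutting planes.
Boyd and Pulleyblank~\cite{BP} observed that integer feasibility lies in $\mathrm{NP}\cap\mathrm{coNP}$ for polyhedra of Chv\'atal rank one.
Cornu\'ejols, Lee and Li~\cite{CLL} pose the existence of a polynomial time algorithm for such polytopes as an open problem, and they solve several special cases.
It is NP-hard to separate over the Chv\'atal closure~\cite{Eis}, to test whether the closure is empty~\cite{CLL}, and to select a best branching disjunction~\cite{MaR}.
Again, these results concern the search for a cut or a disjunction rather than the integer program itself.

In proof complexity this is the difference between automatability and weak automatability~\cite{AB,Pud03}.
G\"o\"os et al.~\cite{GKMP} proved that finding short cutting plane refutations is NP-hard.
Weak automatability asks only to tell formulas with short refutations from satisfiable ones.
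Under cryptographic assumptions it fails for extended Frege and $\mathrm{TC}^0$-Frege systems~\cite{KP,BPR,ACG}.
Those proofs rule out feasible interpolation, which cutting planes does have~\cite{Pud97}.
Weak automatability of resolution, and hence of cutting planes, would solve parity games in polynomial time~\cite{BPT}, but we know of no earlier cryptographic lower bound for cutting planes.

Two lines of work are close to our construction.
Aardal and Lenstra~\cite{AL} and Krishnamoorthy and Pataki~\cite{KrP} study knapsack problems that are hard for branching on variables but thin in one direction, which basis reduction recovers.
The cryptosystems of Ajtai and Dwork~\cite{AD} and Regev~\cite{Regev04,Regev09} use subset sums of points that lie near a secret family of parallel hyperplanes.
Our infeasible instances, and the way we relate them to $\Gap$, follow these cryptosystems.
The additional difficulty here is that the \emph{feasible} instances must also have integrality number at most one.

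\subsection{Statement of Results.}

For $S\subseteq\{1,\ldots,n\}$ and $x\in\R^n$, set $x(S):=\sum_{j\in S}x_j$.

\begin{definition}[One-cut polytope]\label{defOneCut}
A polytope $P\subseteq\R^n$ is a \emph{one-cut polytope} if there are $S\subseteq\{1,\ldots,n\}$ and $\kappa\in\Z$ such that
\begin{enumerate}[(i)]
\item $\kappa\le x(S)<\kappa+1$ for all $x\in P$, and
\item $\{x\in P: x(S)=\kappa\}$ is empty or consists of one integer point.
\end{enumerate}
\end{definition}

The set in (ii) is then the integer hull of $P$.
It is obtained by imposing the single integer constraint $x(S)\in\Z$, so $P$ has integrality number at most one.
It is also obtained by adding the single Chv\'atal--Gomory cut $x(S)\le\kappa$, so $P$ has Chv\'atal rank at most one.
Moreover, branch-and-bound finishes after branching once on $x(S)$.

For a $0/1$ matrix $D$ with $n$ non-zero columns, the \emph{set partitioning polytope} is
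\[
\SP(D):=\{x\in\R^n: Dx=\one,\ x\ge0\}\subseteq[0,1]^n.
\]
Our main result is the following.

\begin{theorem}\label{thmMain}
Suppose that a polynomial time algorithm, possibly randomized, decides whether $\SP(D)\cap\Z^n\neq\emptyset$ for every $D$ such that $\SP(D)$ is a one-cut polytope.
Then $\Gap_{d^3}$ can be solved in randomized polynomial time.
\end{theorem}

The algorithm receives only $D$.
Nothing is assumed about its behavior on other inputs.
The corollary below answers both our question and that of~\cite{CLL}.

\begin{corollary}\label{corMain}
Unless $\Gap_{d^3}$ can be solved in randomized polynomial time, integer feasibility cannot be decided in polynomial time for polytopes of integrality number at most one, nor for polytopes of Chv\'atal rank at most one.
This holds even for polytopes in $[0,1]^n$ that have both properties.
\end{corollary}

The same construction applies to proofs.
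Call a proof system \emph{weakly automatable} if some polynomial time algorithm, given a CNF formula $F$ and a number $N$ in unary, accepts whenever $F$ is satisfiable and rejects whenever $F$ has a refutation of size at most $N$.
See~\cite{AB,Pud03} for equivalent definitions.

\begin{theorem}\label{thmCP}
If the cutting planes system is weakly automatable, then $\Gap_{d^3}$ can be solved in randomized polynomial time.
The same holds for tree-like cutting planes.
\end{theorem}

Our third result explains why we do not prove NP-hardness.

\begin{theorem}\label{thmCoNP}
Fix $k\in\Z_{\ge0}$.
If $\Po(A,b)$ is bounded, $\IP(A,b)=\emptyset$ and $i(A,b)\le k$, then the emptiness of $\IP(A,b)$ has a certificate that can be verified in polynomial time.
Hence, unless $\mathrm{NP}=\mathrm{coNP}$, no polynomial time many-one reduction from an NP-hard problem to integer feasibility produces only polytopes of integrality number at most $k$.
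\end{theorem}

Theorem~\ref{thmMain} places no bound on subdeterminants, and its integer constraint is tailored to one right hand side.
It therefore leaves open the complexity of integer programs with bounded subdeterminants, and of those with an unknown affine TU decomposition that uses few integer constraints.

In Section~\ref{secGeometry} we turn two kinds of modular subset sum instances into one-cut polytopes.
In Section~\ref{secLattice} we generate such instances from a lattice and prove Theorem~\ref{thmMain}.
Section~\ref{secApplications} treats optimization and proves Theorems~\ref{thmCP} and~\ref{thmCoNP}.

\medskip
\noindent\textbf{Notation and preliminaries.}
We write $u\equiv v$ if $u-v$ is integral, and $\{\alpha\}$ for the fractional part of $\alpha\in\R$.
The \emph{statistical distance} of two distributions is the largest difference between the probabilities that they assign to an event.
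A \emph{Gaussian of width $\sigma$} is a random vector $x$ with density proportional to $\exp(-\pi\|x\|_2^2/\sigma^2)$.
For $e\neq0$ and $a>0$ it satisfies
\begin{equation}\label{eqGauss}
\Pr\big(|e^\intercal x|>a\sigma\|e\|_2\big)\le 2\exp(-\pi a^2),
\qquad
\Pr\big(|e^\intercal x|\le a\sigma\|e\|_2\big)\le 2a .
\end{equation}

We use three known lemmas.
The first is a consequence of basis reduction.

\begin{lemma}\label{lemLLL}
A basis $B=(b_1,\ldots,b_d)$ of a given rational lattice with the following properties can be computed in polynomial time:
$\|b_1\|_2\le2^{d/2}\lambda_1(B)$, and $\|s\|_\infty\le3^d$ whenever $Bs$ is a shortest non-zero lattice vector.
\end{lemma}

\begin{proof}
Take an LLL-reduced basis~\cite{LLL}.
Its Gram--Schmidt vectors have length at least $2^{-d/2}\|b_1\|_2$, which gives the first property, and its Gram--Schmidt coefficients $c_{kj}$ satisfy $|c_{kj}|\le1/2$.
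Since $\|Bs\|_2\le\|b_1\|_2$, we have $|s_j+\sum_{k>j}c_{kj}s_k|\le2^{d/2}$ for all $j$.
Downward induction gives $|s_j|\le2^{d/2}(3/2)^{d-j}\le3^d$.
\qed
\end{proof}

The second is the smoothing lemma of Micciancio and Regev~\cite[Lemmas 3.2 and 4.1]{MR}, which rests on work of Banaszczyk.
We apply it to the dual lattice $(B^\intercal)^{-1}\Z^d$ and change coordinates by $B^\intercal$.

\begin{lemma}\label{lemSmooth}
If $x$ is a Gaussian of width $\sigma\ge\sqrt d/\lambda_1(B)$, then $B^\intercal x \bmod \Z^d$ is within statistical distance $2^{-d}$ of the uniform distribution on $\R^d/\Z^d$.
\end{lemma}

The third is the leftover hash lemma for subset sums~\cite{IN,Regev09}.

\begin{lemma}\label{lemHash}
Let $G$ be a finite abelian group.
Let $h_1,\ldots,h_p\in G$ and $z\in\{0,1\}^p$ be uniform and independent.
Then $(h_1,\ldots,h_p,\sum_i z_ih_i)$ is within statistical distance $(|G|\,2^{-p})^{1/2}$ of the uniform distribution on $G^{p+1}$.
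\end{lemma}

\section{A geometric tool for hiding a cut.}\label{secGeometry}

Let $d,\ell,p\in\Z_{\ge1}$ and $q:=2^\ell$.
We view
\[
G:=\{0,1/q,\ldots,(q-1)/q\}^d
\]
as a group under addition modulo $1$.
An \emph{instance} is a tuple $(h,t)=(h_1,\ldots,h_p,t)\in G^{p+1}$.
A \emph{solution} is a vector $y\in\{0,1\}^p$ with $\sum_i y_ih_i\equiv t$.

\begin{definition}[Planted and separated instances]\label{defKey}
A \emph{key} for $h$ is a pair $(s,\varepsilon)\in\Z^d\times\R^p$ with $\|\varepsilon\|_1<1$ and $s^\intercal h_i\equiv\varepsilon_i$ for all $i$.
The instance $(h,t)$ is
\begin{enumerate}[(a)]
\item \emph{planted} if there are a key and a solution $z$ with $(1-2z_i)\varepsilon_i>0$ for all $i$;
\item \emph{separated} if there is a key with $\dist(s^\intercal t,\Z)>\|\varepsilon\|_1$.
\end{enumerate}
\end{definition}

Given a key, define
\begin{equation}\label{eqf}
f(y):=\varepsilon^\intercal y-s^\intercal t .
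\end{equation}
This function is integral at every solution, and it varies by less than one over the unit cube.
The sign condition in (a) makes the solution $z$ its unique minimizer.

\begin{lemma}\label{lemStrip}
Let $(h,t)$ be planted or separated, and let $f$ be defined by the corresponding key.
There is $\kappa\in\Z$ such that $\kappa\le f(y)<\kappa+1$ for all $y\in[0,1]^p$.
In the planted case, $f(y)=\kappa$ holds exactly for $y=z$.
In the separated case it never holds, and there is no solution.
\end{lemma}

\begin{proof}
If $y$ is a solution, then $f(y)\equiv s^\intercal(\sum_i y_ih_i-t)\equiv0$.
In the planted case, set $\kappa:=f(z)\in\Z$.
Every $\varepsilon_i$ is non-zero, and the sign condition gives
\[
f(y)-\kappa=\sum_{i=1}^p|\varepsilon_i|\cdot|y_i-z_i|\le\|\varepsilon\|_1<1\qquad\forall~y\in[0,1]^p .
\]
In the separated case, $|f(y)+s^\intercal t|\le\|\varepsilon\|_1<\dist(s^\intercal t,\Z)$ on the cube.
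So the interval $f([0,1]^p)$ contains no integer.
\qed
\end{proof}

Lemma~\ref{lemStrip} already yields polytopes of integrality number at most one.
On the parallelepiped
\[
\bigg\{(y,u)\in[0,1]^p\times\R^d:\ \sum_{i=1}^p y_ih_i-u=t\bigg\},
\]
the function $f$ agrees with $s^\intercal u-\sum_i(s^\intercal h_i-\varepsilon_i)y_i$, which has integer coefficients.
We now reduce all coefficients, including those of this hidden function, to $0$ and $1$.
To do so, we write the additions as a circuit.
We also list all doublings of the data, so that only the binary digits of $s$ are needed; this device is familiar from lattice-based cryptography~\cite{BGV}.

A \emph{full adder} has three input wires $\alpha_1,\alpha_2,\alpha_3$ and two output wires $\beta_0,\beta_1$.
Its eight \emph{consistent assignments} are the $0/1$ solutions of
\begin{equation}\label{eqAdder}
\alpha_1+\alpha_2+\alpha_3=\beta_0+2\beta_1 .
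\end{equation}

\begin{const}\label{constCircuit}
Let $(h,t)$ be an instance, and set $R:=\{1,\ldots,d\}\times\{0,\ldots,\ell-1\}$.
For $r=(j,a)\in R$, define
\[
g_{ir}:=\{2^a(h_i)_j\}\quad\text{and}\quad \tau_r:=\{2^at_j\}.
\]
Build a circuit with input wires $y_1,\ldots,y_p$ that performs, for each $r\in R$, the additions
\begin{equation}\label{eqAdd}
u_{r,i-1}+y_ig_{ir}=u_{ri}+c_{ri}\qquad(i=1,\ldots,p).
\end{equation}
Each $u_{ri}\in[0,1)$ is stored on $\ell$ wires in binary, and $c_{ri}$ is the overflow wire.
Each addition is a chain of $\ell$ full adders.
The summand wire of an adder is $y_i$ if the corresponding digit of $g_{ir}$ is one.
The other summand wires, the first carries and the digits of $u_{r0}$ are separate wires fixed to zero.
The digits of $u_{rp}$ are fixed to those of $\tau_r$.

Introduce variables $x_w,\bar x_w$ for each wire $w$, a variable $\rho_{\mathfrak a,\pi}$ for each adder $\mathfrak a$ and consistent assignment $\pi$, and variables $v_{ik}$ for $1\le i\le p$ and $1\le k\le|R|$.
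Let $D(h,t)$ be the $0/1$ matrix of the system
\[
\begin{array}{ll}
x_w+\bar x_w=1 & \text{for each wire } w,\\[.1cm]
\sum_\pi\rho_{\mathfrak a,\pi}=1 & \text{for each adder } \mathfrak a,\\[.1cm]
\bar x_w+\sum_{\pi:\,\pi(w)=1}\rho_{\mathfrak a,\pi}=1\quad & \text{for each adder } \mathfrak a \text{ and each of its five wires } w,\\[.1cm]
x_w=1 \text{ or } \bar x_w=1 & \text{for each wire fixed to one or zero, respectively},\\[.1cm]
x_{y_i}+v_{ik}=1 & \text{for all } i \text{ and } k.
\end{array}
\]
\end{const}

The matrix $D(h,t)$ has $O(d\ell^2p)$ rows and columns, and it is computed without knowledge of a key.
Below we denote the variable $x_w$ simply by the name of the wire $w$.

\begin{lemma}\label{lemOneCut}
If $(h,t)$ is planted or separated, then $\SP(D(h,t))$ is a one-cut polytope.
It contains an integer point in the planted case and none in the separated case.
\end{lemma}

\begin{proof}
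Let $x\in\SP(D(h,t))$.
The values of the five wires of an adder form a convex combination of consistent assignments, so they satisfy~\eqref{eqAdder}.
Weighting these equations by the place values of the digits and summing gives~\eqref{eqAdd}.
Summing over $i$ then gives
\begin{equation}\label{eqCarry}
\sum_{i=1}^p c_{ri}=\sum_{i=1}^p y_ig_{ir}-\tau_r\qquad\forall~r\in R .
\end{equation}

Next, suppose that $y$ is integral.
If the three inputs of an adder are integral, then its variables $\rho_{\mathfrak a,\pi}$ are concentrated on the one consistent assignment with these inputs.
By induction along the circuit, $x$ is integral and is determined by $y$.
Such a point $x$ exists exactly when $\sum_i y_ig_{ir}\equiv\tau_r$ for all $r$.
The congruences with $a=0$ say that $y$ is a solution, and they imply the others.

Let $(s,\varepsilon)$ be the key from Definition~\ref{defKey}.
For $r=(j,a)$, let $\xi_r\in\{0,1\}$ be the coefficient of $2^a$ in the binary expansion of $s_j\bmod q$.
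Then $\sum_r\xi_rg_{ir}\equiv s^\intercal h_i$ and $\sum_r\xi_r\tau_r\equiv s^\intercal t$.
Hence
\[
n_i:=\sum_{r\in R}\xi_rg_{ir}-\varepsilon_i
\]
is an integer.
It satisfies $0\le n_i\le|R|$ because $0\le g_{ir}<1$ and $|\varepsilon_i|<1$.
By~\eqref{eqCarry}, there is an integer $\nu$, independent of $x$, such that
\begin{equation}\label{eqHidden}
\sum_{r\in R}\sum_{i=1}^p\xi_rc_{ri}-\sum_{i=1}^p n_iy_i
=\varepsilon^\intercal y-\sum_{r\in R}\xi_r\tau_r=f(y)+\nu .
\end{equation}
Let $S$ index the variables $c_{ri}$ with $\xi_r=1$ and the variables $v_{ik}$ with $k\le n_i$.
Since $v_{ik}=1-y_i$, we obtain
\[
x(S)=f(y)+\nu+\sum_{i=1}^p n_i\qquad\forall~x\in\SP(D(h,t)).
\]
By Lemma~\ref{lemStrip}, condition (i) of Definition~\ref{defOneCut} holds.
In the separated case, $x(S)$ is never an integer.
In the planted case, it is an integer exactly when $y=z$, and we have seen that this describes one point, which is integral.
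\qed
\end{proof}

\section{From short lattice vectors to the integrality number.}\label{secLattice}

We now draw instances from a lattice in such a way that a short lattice vector, if there is one, provides a key.
Throughout this section,
\[
\ell:=4d,\qquad q:=2^{4d},\qquad p:=5d^2,\qquad \sigma:=d^{-5/2},
\]
and $o(1)$ denotes a quantity that tends to zero as $d\to\infty$, uniformly in the lattice.
We assume that $B$ is as in Lemma~\ref{lemLLL}.
If $\|b_1\|_2\le1$, then $\Gap$ is already decided.
So we may also assume
\begin{equation}\label{eqLower}
\lambda_1(B)>2^{-d/2}.
\end{equation}

\begin{const}\label{constSample}
Choose independently a uniform $z\in\{0,1\}^p$, Gaussians $x_1,\ldots,x_p\in\R^d$ of width $\sigma$, and a Gaussian $x_0\in\R^d$ of width $d^{1/4}\sigma$.
Define $h_i\in G$ by
\[
h_i\equiv\frac1q\Big\lfloor q\,B^\intercal\big(x_i+(1-2z_i)x_0\big)\Big\rfloor\qquad(i=1,\ldots,p),
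\]
where the floor is taken component-wise.
Let $\mathcal D_1$ be the distribution of $(h,t)$ when $t\equiv\sum_i z_ih_i$.
Let $\mathcal D_0$ be the distribution of $(h,t)$ when $t\in G$ is uniform and independent of $h$.
\end{const}

Using polynomially many bits of each Gaussian, both distributions can be sampled in polynomial time up to statistical distance $o(1)$.

The term $(1-2z_i)x_0$ is what distinguishes Construction~\ref{constSample} from the subset sums in~\cite{AD,Regev04}.
It aligns the signs of the unknown key with the solution $z$.
The next two lemmas show that it does so if the lattice has a short vector, and that it reveals almost nothing about $z$ if the lattice has none.

\begin{lemma}\label{lemYes}
Suppose $\lambda_1(B)\le1$.
Then a sample from $\mathcal D_1$ is planted with probability $1-o(1)$, and a sample from $\mathcal D_0$ is separated with probability $1-o(1)$.
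\end{lemma}

\begin{proof}
Let $e=Bs$ be a shortest non-zero lattice vector, and set $\eta:=\sigma\|e\|_2$.
By~\eqref{eqLower},
\[
d^{-5/2}\,2^{-d/2}<\eta\le d^{-5/2}.
\]
By~\eqref{eqGauss}, the inequalities
\begin{equation}\label{eqGood}
|e^\intercal x_i|\le d^{1/8}\eta\quad(i=1,\ldots,p)
\qquad\text{and}\qquad
3d^{1/8}\eta\le|e^\intercal x_0|\le d^{3/8}\eta
\end{equation}
all hold, except with probability at most
\[
2(p+1)\exp(-\pi d^{1/4})+6d^{-1/8}=o(1).
\]
Assume that they hold.
After possibly replacing $s$ by $-s$, we have $e^\intercal x_0>0$.

Since $s^\intercal B^\intercal x=e^\intercal x$ for all $x$, the definition of $h_i$ gives
\[
s^\intercal h_i\equiv\varepsilon_i:=(1-2z_i)\,e^\intercal x_0+e^\intercal x_i+\delta_i,
\]
where $\delta_i$ is the error caused by the floor.
For large $d$, Lemma~\ref{lemLLL} yields
\[
|\delta_i|\le\|s\|_1/q\le d\,(3/16)^d\le\eta .
\]
By~\eqref{eqGood}, the first term of $\varepsilon_i$ is larger in absolute value than the other two together.
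Therefore
\[
(1-2z_i)\varepsilon_i>0\quad\forall~i
\qquad\text{and}\qquad
\|\varepsilon\|_1\le p\cdot2d^{3/8}\eta\le10d^{-1/8}.
\]
For large $d$, the pair $(s,\varepsilon)$ is thus a key.
Under $\mathcal D_1$ the vector $z$ is a solution, so the instance is planted.

The entries of $s$ are coprime because $e$ is a shortest vector.
Under $\mathcal D_0$, the number $\{s^\intercal t\}$ is therefore uniform on $\{0,1/q,\ldots,(q-1)/q\}$.
It lies within $10d^{-1/8}$ of an integer with probability at most $20d^{-1/8}+1/q=o(1)$.
In all other cases the instance is separated.
\qed
\end{proof}

\begin{lemma}\label{lemNo}
If $\lambda_1(B)>d^3$, then $\mathcal D_0$ and $\mathcal D_1$ have statistical distance $o(1)$.
\end{lemma}

\begin{proof}
We have $\sigma\ge\sqrt d/\lambda_1(B)$.
Condition on $z$ and $x_0$.
The vectors $h_1,\ldots,h_p$ are then independent.
The uniform distribution on $\R^d/\Z^d$ is invariant under translations, and rounding maps it to the uniform distribution on $G$.
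By Lemma~\ref{lemSmooth}, each $h_i$ is within distance $2^{-d}$ of uniform, whatever the values of $z$ and $x_0$.
Hence $(z,h)$ is within distance $p2^{-d}$ of the uniform distribution on $\{0,1\}^p\times G^p$.

It follows that $\mathcal D_0$ is within distance $p2^{-d}$ of the uniform distribution on $G^{p+1}$.
Since $|G|=2^{4d^2}$ and $p=5d^2$, Lemma~\ref{lemHash} shows that $\mathcal D_1$ is within distance $p2^{-d}+2^{-d^2/2}$ of the same distribution.
\qed
\end{proof}

We combine the two lemmas by a coin-guessing test, as in Goldreich and Goldwasser~\cite{GG}.

\begin{lemma}\label{lemReduction}
Suppose that a polynomial time algorithm, possibly randomized, accepts every planted instance and rejects every separated instance.
Then $\Gap_{d^3}$ can be solved in randomized polynomial time.
\end{lemma}

\begin{proof}
We may assume that the algorithm errs with probability at most $1/100$ on planted and on separated instances.
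We stop it when it exceeds its time bound, so that it answers on every input.
For $d$ below any fixed constant, Lemma~\ref{lemLLL} lets us compute $\lambda_1(B)$ by enumeration.
So let $d$ be large.

In one trial, choose a uniform bit $\beta$, draw an instance from $\mathcal D_\beta$, and run the algorithm.
The trial succeeds if $\beta=1$ and the algorithm accepts, or if $\beta=0$ and it rejects.
If $\lambda_1(B)\le1$, then a trial succeeds with probability at least $0.9$ by Lemma~\ref{lemYes}.
If $\lambda_1(B)>d^3$, then it succeeds with probability at most $1/2+o(1)\le0.6$ by Lemma~\ref{lemNo}, regardless of what the algorithm does.
Run $100$ independent trials, and report $\lambda_1(B)\le1$ if more than $75$ succeed.
By Hoeffding's inequality, the report is wrong with probability at most $\exp(-4.5)$.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thmMain}]
Given an instance $(h,t)$, run the assumed algorithm on $D(h,t)$.
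By Lemma~\ref{lemOneCut}, this accepts planted instances and rejects separated ones.
Now apply Lemma~\ref{lemReduction}.
\qed
\end{proof}

The polytopes used in this proof have $O(d^5)$ variables and constraints, independently of the encoding length of $B$.

\section{Further applications to integer programming.}\label{secApplications}

We first show that knowing a feasible solution does not remove the difficulty.
We then turn to cutting plane proofs and to certificates of infeasibility.

\subsection{Optimization from a known solution.}

\begin{corollary}\label{corOpt}
Unless $\Gap_{d^3}$ can be solved in randomized polynomial time, no polynomial time algorithm minimizes a single variable over the integer points of every set partitioning polytope that has integrality number and Chv\'atal rank at most one.
This holds even if an integer point of the polytope is given.
\end{corollary}

\begin{proof}
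Let $\SP(D)$ be a one-cut polytope, with $S$ and $\kappa$ as in Definition~\ref{defOneCut}.
Append an all-ones column to $D$, and call the new variable $\theta$.
The new set partitioning polytope is
\[
\widehat P=\conv\big(\{(0,1)\}\cup(\SP(D)\times\{0\})\big),
\]
and $(0,1)$ is an integer point in it.
On $\widehat P$, the integral linear function $x(S)+\kappa\theta$ takes values in $[\kappa,\kappa+1)$.
The face on which it equals $\kappa$ is the convex hull of $(0,1)$ and at most one other integer point.
So $\widehat P$ has integrality number and Chv\'atal rank at most one.
The minimum of $\theta$ over its integer points is $0$ if $\SP(D)$ contains an integer point, and it is $1$ otherwise.
Apply Theorem~\ref{thmMain}.
\qed
\end{proof}

\subsection{Cutting plane proofs.}

A \emph{cutting plane refutation} of a CNF formula starts from the bounds $0\le x_j\le1$ and the usual linear inequality for each clause.
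It derives $0\ge1$ by forming non-negative integer combinations and by the division rule, which infers $a^\intercal x\ge\lceil\beta/k\rceil$ from $ka^\intercal x\ge\beta$ for an integer vector $a$ and $k\in\Z_{\ge1}$.
Its size is its total encoding length in binary.
It is \emph{tree-like} if every derived inequality is used at most once.

\begin{proof}[of Theorem~\ref{thmCP}]
Let $F(h,t)$ be the following formula on the wires of the circuit in Construction~\ref{constCircuit}.
It has a clause excluding each inconsistent assignment of each adder, and a unit clause for each fixed wire.
The formula is satisfiable exactly when $(h,t)$ has a solution.
In particular, it is satisfiable for planted instances.

We claim that for separated instances it has a tree-like refutation whose size is bounded by a fixed polynomial in $d$, $\ell$ and $p$.
The two inequalities that make up~\eqref{eqAdder} are valid for the $0/1$ points that satisfy the clauses of the adder.
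By Chv\'atal's theorem~\cite{Chv}, they can be derived from these clauses.
Only five variables are involved, so the derivations can be taken tree-like and of constant size.

Let $w$ denote the left hand side of~\eqref{eqHidden}, which is a linear form with integer coefficients.
The proof of Lemma~\ref{lemOneCut} obtains~\eqref{eqHidden} as a linear combination of the adder equations and the values of the fixed wires.
After multiplication by $q$, all multipliers are integers with polynomially many bits, and the identity reads
\[
qw=\sum_{i=1}^p(q\varepsilon_i)\,y_i-q\sum_{r\in R}\xi_r\tau_r .
\]
All its coefficients are integers.
By Lemma~\ref{lemStrip}, there is $\kappa'\in\Z$ such that the right hand side lies strictly between $q\kappa'$ and $q(\kappa'+1)$ for all $y\in[0,1]^p$.
Its minimum and maximum over the cube are integers.
Adding suitable multiples of the bounds on $y$ therefore derives
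\[
qw\ge q\kappa'+1\qquad\text{and}\qquad -qw\ge-q(\kappa'+1)+1 .
\]
The division rule gives $w\ge\kappa'+1$ and $-w\ge-\kappa'$, whose sum is $0\ge1$.
Each of the two displayed inequalities uses at most one inequality per adder.
Deriving these separately for the two makes the refutation tree-like, and the claim follows.

Now run a weak automating algorithm, for either version of the system, on $F(h,t)$ with $N$ equal to the size bound of the claim.
It accepts planted instances and rejects separated ones, so Lemma~\ref{lemReduction} applies.
\qed
\end{proof}

\subsection{Certificates for a fixed integrality number.}

The matrix $W$ is not immediately a certificate, because its entries may be large.
We replace it by a branching tree, as in~\cite{Lenstra}.
We use the flatness theorem: there is a non-decreasing function $\omega$ such that every full-dimensional polytope in $\R^k$ without integer points has width at most $\omega(k)$ along some non-zero integer vector.
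See~\cite{Sch} for this theorem and for the standard bounds on encoding lengths used below.

\begin{proof}[of Theorem~\ref{thmCoNP}]
We prove the following statement by induction on $k$.
If $P$ is a rational polytope and some $W\in\Z^{k\times n}$ satisfies $Wx\notin\Z^k$ for all $x\in P$, then $P\cap\Z^n=\emptyset$ has a certificate that can be verified in time polynomial in the encoding length of $P$.
The degree of the polynomial may depend on $k$.

If $P$ is empty, or if its affine hull contains no integer point, then this can be checked in polynomial time.
This covers $k=0$.
Otherwise, compute a bijective parametrization $x=x^0+Ux'$, $x'\in\Z^{n'}$, of the integer points in the affine hull.
It turns $P$ into a full-dimensional polytope $P'\subseteq\R^{n'}$ of polynomial encoding length, and $WUx'\notin\Z^k$ for all $x'\in P'$.
In particular, $WU\neq0$.

Let the rows of $W'\in\Z^{k'\times n'}$ be a basis of the lattice generated by the rows of $WU$, so $1\le k'\le k$.
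The polytope $W'P'\subseteq\R^{k'}$ is full-dimensional and contains no integer point.
By the flatness theorem, it has width at most $\omega(k)$ along a primitive integer vector.
After a change of lattice basis, the first row $w$ of $W'$ varies by at most $\omega(k)$ over $P'$.
The polytope $P'$ contains a ball of radius $2^{-L}$, where $L$ is polynomial in its encoding length.
Thus $\|w\|_2\le\omega(k)2^{L}$, and $w$ has polynomial encoding length.

At most $\omega(k)+1$ of the slices $\{x'\in P': wx'=j\}$ with $j\in\Z$ are non-empty, and linear programming identifies them.
On each slice, the remaining $k'-1$ rows of $W'$ are never simultaneously integral.
By induction, each slice has a certificate.
These certificates, together with $w$, form the certificate for $P$.

A valid certificate proves $P\cap\Z^n=\emptyset$ whether or not the bound on $i(A,b)$ holds.
A reduction as in the theorem would therefore place an NP-hard problem in coNP.
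\qed
\end{proof}

\end{document}
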